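\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thesection.\arabic{thm}\ }}{\medskip}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\it #1.\ }}{\hfill$\square$\medskip}
\newenvironment{note}[1][Note]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\def\eq#1{{\rm(\ref{#1})}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\w{\wedge}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Existence Theory for Circle-Invariant Coassociative 4-folds}
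\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\large\bf Abstract}
\end{center}

\noindent We reduce the equations for coassociative 4-folds in $\R^7$ with a circle symmetry to one equation of Monge--Amp\`ere type on $\R^3$, and solve it without any smallness hypothesis. For all smooth Dirichlet data on a uniformly convex domain containing the origin, the convex solutions form a closed half-line. Its interior points give nonsingular 4-folds and its endpoint gives a singular one. We describe the possible tangent cones, and prove that the only centrally symmetric one with an isolated singularity is the Lawson--Osserman cone. We then construct a complete nonplanar coassociative 4-fold which is diffeomorphic to $\R^4$ and has density less than 2 at infinity, and a complete one which has a single Lawson--Osserman singularity but is not a cone.

\section{Introduction}

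This article is about the existence of coassociative 4-folds in $\R^7$ which are not close to any known solution, and about the singularities they form. Let the circle act on $\R^7=\R^3\oplus\C^2$ by
$$(y,z_1,z_2)\mapsto(y,e^{i\theta}z_1,e^{-i\theta}z_2),$$
and let $\mu:\C^2\to\R^3$ be the Hopf map, normalised so that $|\mu(z)|=\frac12|z|^2$. For a convex function $\Phi(X)$ on a domain in $\R^3$, the 4-fold $N(\Phi)$ given by $y=\nabla\Phi(\mu(z))$ is coassociative when
\begin{equation}\label{maineq}
\det D^2\Phi=\frac{\Delta\Phi}{2|X|}\,.
\end{equation}
The meaning of \eq{maineq} and of $N(\Phi)$ for nonsmooth $\Phi$ is given in $\S$\ref{solsection}. Our main results are the following.

\begin{thm}\label{mainthm}
Let $\Omega\subseteq\R^3$ be a bounded, smooth, uniformly convex domain containing $0$ and let $g\in C^\infty(\partial\Omega)$. There exists $h_0\in\R$ with these properties.
\begin{itemize}
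\item[\emph{(a)}] A convex solution $\Phi_h\in C^0(\overline\Omega)$ of \eq{maineq} with $\Phi_h|_{\partial\Omega}=g$ and $\Phi_h(0)=h$ exists if and only if $h\leq h_0$, and it is unique.
\item[\emph{(b)}] If $h<h_0$, then $N(\Phi_h)$ is an embedded real analytic coassociative 4-fold, diffeomorphic to the total space of $\mathcal O(-1)\to\C\mathbb P^1$.
\item[\emph{(c)}] The singular set of $N(\Phi_{h_0})$ is a nonempty compact convex subset of $\R^3\oplus\{0\}$ of dimension at most 2.
\item[\emph{(d)}] Suppose $\Omega$ and $g$ are invariant under a subgroup of ${\rm O}(3)$ which contains $-1$ and acts irreducibly. Then $N(\Phi_{h_0})$ is a graph over $\mu^{-1}(\Omega)$ with exactly one singular point, where the tangent cone is the Lawson--Osserman cone.
\end{itemize}
\end{thm}

Let $\mathcal C$ be the product of a line with the Harvey--Lawson special Lagrangian $T^2$-cone. Its density is $\pi/\sqrt3\approx1.814$. The density of the Lawson--Osserman cone is $16/9\approx1.778$.

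\begin{thm}\label{entirethm}
The cone $\mathcal C$, with multiplicity one, is the unique tangent cone at infinity of:
\begin{itemize}
\item[\emph{(a)}] a properly embedded real analytic coassociative 4-fold in $\R^7$ which is diffeomorphic to $\R^4$;
\item[\emph{(b)}] a coassociative cycle in $\R^7$ with exactly one singular point, where the tangent cone is the Lawson--Osserman cone.
\end{itemize}
\end{thm}

\noindent Both theorems rest on Theorem \ref{conethm}, which sorts the cones defined by convex solutions into four types and characterises the Lawson--Osserman cone among them.

\smallskip

The starting point for this work is Lotay's deformation theory of asymptotically conical coassociative 4-folds \cite{Lotay}. That theory describes the moduli space near a given 4-fold, as does the theory for 4-folds with boundary \cite{KovLot}. It does not produce a first solution or say how the moduli space ends. Examples have come mainly from complex and special Lagrangian geometry, from ordinary differential equations \cite{AslanTrinca,HarLaw,Lotaysym}, from pseudoholomorphic curves \cite{Fox} and from gluing (see \cite{Galt} for an account of the last).

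The basic example in \cite{Lotay} is the Harvey--Lawson family, in which a 2-sphere shrinks to the vertex of the Lawson--Osserman cone \cite{LawOss}. This family is the radial case of Theorem \ref{mainthm}. Lotay also proves that a connected asymptotically conical coassociative 4-fold with rate less than $-2$ and $b^2_+=0$ is a plane. Theorem \ref{entirethm}(a) shows that no topological test of this kind applies to all complete coassociative 4-folds of density less than 2. The complex graph $w_3=w_1w_2$ is also a nonplanar $\R^4$, but it has density 2. The minimal graphs of Ding and Yuan \cite{DingYuan} have density $16/9$, but they are not coassociative.

Our model is Joyce's theory of circle-invariant special Lagrangian 3-folds \cite{Joyce}. Esfahani and Li \cite{EsfLi} use Gibbons--Hawking coordinates, as we do, to reduce a special Lagrangian problem to a Monge--Amp\`ere equation in two variables. Cylindrical tangent cones at infinity go back to the minimal graphs of \cite{BDG}, and special Lagrangians with cylindrical tangent cones are constructed in \cite{Ye}. The Lawson--Osserman cone is known to be rigid under small deformations \cite{DingZhang,Lotaystab}. Our characterisation of it needs symmetry but no closeness.

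The results fall short of a complete theory in three respects. Every 4-fold here is circle-invariant and comes from a convex function. We do not know whether central symmetry can be dropped from the last part of Theorem \ref{conethm}. We also do not know whether the conclusion of Theorem \ref{mainthm}(d) holds for all data.

\smallskip

In $\S$\ref{dfnsection} we fix notation and reduce by the circle action. In $\S$\ref{solsection} we define convex solutions and prove compactness and comparison results for them. Tangent cones and regularity are treated in $\S$\ref{conesection}. We prove Theorem \ref{mainthm} in $\S$\ref{dirsection}, and construct the examples of Theorem \ref{entirethm} in $\S$\ref{exsection}.

\section{Circle-invariant coassociative submanifolds of {\boldmath $\R^7$}}\label{dfnsection}

Write $y=(x_1,x_2,x_3)$, $z_1=x_4+ix_5$ and $z_2=x_6+ix_7$. Define real 2-forms by $\omega_1=dx_4\w dx_5+dx_6\w dx_7$ and $\omega_2-i\omega_3=dz_1\w dz_2$. With sums taken over cyclic permutations $(i,j,k)$ of $(1,2,3)$, the ${\rm G}_2$ forms of \cite{Lotay} are
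$$\varphi=dy_{123}+\sum dy_i\w\omega_i,\qquad *\varphi=\tfrac12\omega_1^2+\sum dy_{jk}\w\omega_i .$$

\begin{dfn}
A \emph{coassociative cycle} in an open subset of $\R^7$ is a locally integral 4-current $N$ without boundary which is calibrated by $*\varphi$. Its \emph{density ratio} is $\Theta_N(a,r)=\|N\|(B_r(a))/(\frac12\pi^2r^4)$.
\end{dfn}

We use the following standard facts \cite{HarLaw,Simon}. Coassociative cycles are area-minimising, and their mass measures converge when the currents do. The ratio $\Theta_N(a,r)$ is continuous and nondecreasing in $r$, and its limit as $r\to0$ is upper semicontinuous in $N$. Limits of rescalings about a point are cones, and so are limits of rescalings at infinity when $\Theta_N$ is bounded. We also need Allard's theorem.

\begin{thm}[\cite{Allard}]\label{allardthm}
There exist $\ep_0,c_0>0$ such that, if $N$ is a coassociative cycle in $B_r(a)$, $a\in\spt N$ and $\Theta_N(a,r)\leq1+\ep_0$, then $N\cap B_{c_0r}(a)$ is a real analytic submanifold with multiplicity one and second fundamental form bounded by $(c_0r)^{-1}$.
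\end{thm}

Let $v$ generate the circle action and define $X=\mu(z)$ by
$$X_1=\tfrac12\big(|z_2|^2-|z_1|^2\big),\qquad X_2-iX_3=iz_1z_2 .$$
Then $dX_i=v\cdot\omega_i$ and $|v|^2=|z|^2=2|X|$. On $\{z\neq0\}$ put
$$V=\frac1{2|X|}\,,\qquad\theta=V\langle v,\,.\,\rangle .$$
The metric on $\C^2$ is $V|dX|^2+V^{-1}\theta^2$, and $\omega_i=\theta\w dX_i-V\,dX_{jk}$. It is enough to check this at $z=(1,0)$, since the formulae are equivariant under dilations and under the ${\rm SU}(2)$ which rotates the $\omega_i$. Hence
\begin{align}
\varphi&=dy_{123}-V\sum dy_i\w dX_{jk}-\theta\w\sum dy_i\w dX_i,\label{phieq}\\
*\varphi&=\theta\w\Big(\sum dy_{jk}\w dX_i-V\,dX_{123}\Big)-V\sum dy_{jk}\w dX_{jk}.\label{starphieq}
\end{align}

\section{Convex solutions}\label{solsection}

\subsection{Potentials and their cycles}

The facts from convex analysis used here are in \cite[Chapters 11 \& 12]{RockWets}. A \emph{potential} is a lower semicontinuous convex function $\Phi:\R^3\to\R\cup\{\infty\}$ which is not identically $\infty$. A convex function on a compact convex set is extended by $\infty$. We always write $\Psi$ for the Legendre transform of $\Phi$, and
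$$G=\{(y,X):y\in\partial\Phi(X)\}=\{(y,X):X\in\partial\Psi(y)\}$$
for the graph of the subdifferential.

The map $p=y+X$ is a bi-Lipschitz homeomorphism from $G$ to $\R^3$, and $X(p)$ and $y(p)$ are 1-Lipschitz gradients of convex functions. Thus, for almost every $p$, the matrix $DX=I-Dy$ is symmetric with eigenvalues $a_i\in[0,1]$. Where $X\neq0$ we define angles
$$\vt_i=\arg\big(1-a_i+\sqrt{-1}\,a_i\sqrt V\,\big)\in[0,\pi/2].$$

\begin{dfn}\label{soldfn}
Let $\Omega\subseteq\R^3$ be open. We call $\Phi$, or $\Psi$, a \emph{solution on $\Omega$} if $\vt_1+\vt_2+\vt_3=\pi/2$ for almost every $p$ with $X(p)\in\Omega\setminus\{0\}$. It is \emph{entire} if $\Omega=\R^3$. We put
$$N(\Phi)=\{(y,z):(y,\mu(z))\in G,\ \mu(z)\in\Omega\setminus\{0\}\},$$
oriented by $\theta\w dp_{123}$, and identify $N(\Phi)$ with the current it defines. The \emph{core} is the closed convex set
$$K=\partial\Phi(0)=\{p:X(p)=0\},$$
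which is the set of minima of $\Psi$.
\end{dfn}

Write $\sigma_k$ for the elementary symmetric functions of the eigenvalues of a symmetric matrix. Where $\Phi$ is $C^2$ the condition on the angles is \eq{maineq}. Where $\Psi$ is $C^2$, the $\tan\vt_i$ are the eigenvalues of $\sqrt V\,D^2\Psi$, and the condition is
\begin{equation}\label{sigmaeq}
\sigma_2(D^2\Psi)=2|\nabla\Psi| .
\end{equation}
The class of solutions is preserved by ${\rm O}(3)$ and by translations in $y$.

\begin{prop}\label{cycleprop}
If $\Phi$ is a solution on $\Omega$, then $N=N(\Phi)$ is a coassociative cycle in $\R^3\times\mu^{-1}(\Omega)$, and for all $y_0$, $r$ and $\delta$,
\begin{equation}\label{masseq}
\|N\|\big(\{|y-y_0|<r,\ |z|<\delta\}\big)\leq24\pi r^2\delta^2 .
\end{equation}
If $0\in\Omega$, then $\spt N\cap\{z=0\}$ is the boundary $\bd K$ of $K$ in $\R^3$.
\end{prop}

\begin{proof}
Away from $\{z=0\}$, $N$ is a circle bundle over an open subset of $G$, so it is a Lipschitz submanifold without boundary. Put
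$$Z=\det\big(Dy+\sqrt{-1}\sqrt V\,DX\big)=|Z|\,e^{\sqrt{-1}(\vt_1+\vt_2+\vt_3)} .$$
Since $DX$ is symmetric, $\sum dy_i\w dX_i$ vanishes on $G$. By \eq{phieq} and \eq{starphieq},
$$\varphi|_N=\Re Z\,dp_{123},\qquad *\varphi|_N=V^{-1/2}\Im Z\,\theta\w dp_{123}.$$
The volume form of $N$ is $V^{-1/2}|Z|\,\theta\w dp_{123}$, so $N$ is calibrated.

By \eq{starphieq}, the mass of $N$ over a subset of $G$ is at most $2\pi$ times the integral of $\sum dy_{jk}\w dX_i$ over that subset. Each summand is the Jacobian of a Lipschitz map $p\mapsto(X_i,y_j,y_k)$. Two points in one fibre of this map satisfy $\langle y-y',X-X'\rangle=0$. Equality then holds in both subgradient inequalities, so the segment joining the points lies in $G$. The fibres are therefore connected, and every finite nonempty fibre is a point. By the area formula, each summand contributes at most the volume $\delta^2(2r)^2$ of a box containing the image. This proves \eq{masseq}.

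Cutting off a test form at $|z|\approx\delta$ changes $\partial N$ by $O(\delta)$, by \eq{masseq}. Hence $\partial N=0$ across $\{z=0\}$. Finally, $\spt N$ corresponds to the closure of $\{p:X(p)\neq0\}$, which meets $K$ in $\bd K$.
\end{proof}

Convergence of potentials will mean epi-convergence. By Attouch's theorem \cite[Theorem 12.35]{RockWets}, this is equivalent, up to additive constants, to locally uniform convergence of the maps $X(p)$. In particular, any sequence with $\Phi_j\geq0=\Phi_j(0)$ has a convergent subsequence. The core of the limit contains every limit of points in the cores of the $\Phi_j$.

\begin{prop}\label{limitprop}
Let $\Phi_j\to\Phi$, where $\Phi_j$ is a solution on $\Omega_j$. If each compact subset of $\Omega\setminus\{0\}$ lies in $\Omega_j$ for large $j$, then $\Phi$ is a solution on $\Omega$. If the same holds for compact subsets of $\Omega$, then $N(\Phi_j)\to N(\Phi)$ in $\R^3\times\mu^{-1}(\Omega)$.
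\end{prop}

\begin{proof}
The $3\times3$ minors of $(Dy,DX)$ converge weakly$^*$ in $L^\infty$, and $V(X(p))$ converges locally uniformly where $X\neq0$. So $\Re Z=0$ and $\Im Z\geq0$ in the limit. Since $Z\neq0$ and $\sum\vt_i\in[0,3\pi/2]$, we get $\sum\vt_i=\pi/2$. Weak convergence of minors also gives convergence of the currents away from $\{z=0\}$, and \eq{masseq} controls the rest.
\end{proof}

\begin{prop}\label{freeregprop}
The cycle $N(\Phi)$ is a real analytic submanifold away from $\{z=0\}$. Consequently $G$ is smooth, with $\sum\vt_i=\pi/2$, at every point where $X\in\Omega\setminus\{0\}$.
\end{prop}

\begin{proof}
Take a point of $N$ with $z\neq0$ and let $V_0$ be the value of $V$ there. Since $\partial\Phi$ is monotone, $G$ is the graph of a 1-Lipschitz map in the coordinates $y\pm\sqrt{V_0}\,X$. This is the rotation used for special Lagrangian graphs in \cite{Yuan}. Any tangent cone of $N$ at the point is thus $\R\times L$, with multiplicity one, where $L$ is an area-minimising cone and a Lipschitz graph over $\R^3$. Stationary Lipschitz graphs of dimension three are real analytic \cite{FC}, so $L$ is a plane. Now apply Theorem \ref{allardthm}.
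\end{proof}

\subsection{Comparison}

For a positive definite matrix $H$ put $q(H)=\det H/\tr H$. Since $1/q=\sum_{i<j}(\lambda_i\lambda_j)^{-1}$ in terms of the eigenvalues, $q$ is strictly increasing.

\begin{lem}\label{touchlem}
Let $\Phi$ be a solution on $\Omega$ and let $u$ be a $C^2$ function.
\begin{itemize}
\item[\emph{(a)}] At a local maximum of $\Phi-u$ in $\Omega\setminus\{0\}$, we have $D^2u>0$ and $q(D^2u)\geq V$.
\item[\emph{(b)}] At a local minimum of $\Phi-u$ in $\Omega\setminus\{0\}$ where $D^2u>0$, we have $q(D^2u)\leq V$.
\item[\emph{(c)}] At a local maximum of $\Psi-u$ where $\nabla u\in\Omega\setminus\{0\}$, we have $\sigma_2(D^2u)\geq2|\nabla u|$.
\end{itemize}
Here the functions are assumed finite at the point in question.
\end{lem}

\begin{proof}
In (a) and (b), let $X_0$ be the point. Then $(\nabla u(X_0),X_0)$ is a smooth point of $G$. Put $\lambda_i=(1-a_i)/a_i\in[0,\infty]$ there, so that $\sum\arctan(\lambda_i/\sqrt V)=\pi$. Along a curve in $G$ through this point, $\Phi-u$ has second derivative
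$$\langle\dot y,\dot X\rangle-D^2u(\dot X,\dot X).$$

In case (b), it follows that $D^2u\leq{\rm diag}(\lambda_i)$ on the span of the directions with $\lambda_i<\infty$. By the min-max principle, the ordered eigenvalues of $D^2u$ are at most the $\lambda_i$. In case (a), $\Phi$ lies between an affine and a quadratic function which agree at $X_0$. So $|y-\nabla u(X_0)|\leq C|X-X_0|$ on $G$ nearby, all the $\lambda_i$ are finite and positive, and $D^2u\geq{\rm diag}(\lambda_i)$. For positive numbers $\lambda_i'$, the sign of $\sum\arctan(\lambda'_i/\sqrt V)-\pi$ is the sign of $q({\rm diag}(\lambda_i'))-V$. This gives (a) and (b).

The proof of (c) is that of (a), with $y$ and $X$ exchanged.
\end{proof}

Applying the lemma to $u\pm\ep|X|^2$ gives a comparison principle.

\begin{cor}\label{compcor}
Let $\Phi$ be a solution on $\Omega$ which is continuous on $\overline U$, where $U\subseteq\Omega\setminus\{0\}$ is bounded and open. Let $u\in C^2(U)\cap C^0(\overline U)$ have $D^2u>0$. If $q(D^2u)\geq V$ and $u\leq\Phi$ on $\partial U$, then $u\leq\Phi$ on $U$. The same holds with all three inequalities reversed.
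\end{cor}

The next result is the usual nondegeneracy estimate from the obstacle problem.

\begin{lem}\label{nondeglem}
Let $\Psi$ be a solution on $\Omega\supseteq\{|X|\leq r^2\}$ with $\min\Psi=0$. If $y_0$ is not an interior point of $K$, then $\sup_{B_r(y_0)}\Psi\geq r^3/10$.
\end{lem}

\begin{proof}
We may assume $\Psi$ is finite on $B_r(y_0)$. Take $y_1$ near $y_0$ with $\Psi(y_1)>0$, and put $u=|y-y_1|^3/10$. Then $\sigma_2(D^2u)<2|\nabla u|$ away from $y_1$. The maximum of $\Psi-u$ on a closed ball about $y_1$ inside $B_r(y_0)$ is positive. It is not attained at $y_1$, since $0\notin\partial\Psi(y_1)$, nor at another interior point, by Lemma \ref{touchlem}(c). So it is attained on the boundary. Let $y_1\to y_0$.
\end{proof}

\section{Tangent cones}\label{conesection}

Let $\Psi$ be a solution on $\Omega\ni0$ and let $y_0\in\bd K$. The function
$$\Psi_r(y)=r^{-3}\big(\Psi(y_0+ry)-\Psi(y_0)\big)$$
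is a solution on $r^{-2}\Omega$ whose cycle is $r^{-1}(N-y_0)$. By Proposition \ref{limitprop}, every tangent cone of $N$ at $y_0$ is the cycle of an entire solution. When $\Psi$ is entire the same is true at infinity, since \eq{masseq} bounds $\Theta_N$.

The cycle of an entire solution determines $X(p)$ wherever $X(p)\neq0$, and hence determines $G$. So if the cycle is a cone, then $G$ is invariant under $(y,X)\mapsto(ry,r^2X)$. After adding a constant, $\Psi$ is then nonnegative and homogeneous of degree 3.

\begin{thm}\label{conethm}
Let $\Psi\not\equiv0$ be an entire solution which is homogeneous of degree 3, with $\Psi\geq0=\Psi(0)$. Then one of the following holds for $\Psi$ and its cycle $N$.
\begin{itemize}
\item[\emph{(i)}] $K$ is a half-space, $\Psi=\infty$ off $K$, and $N$ is a plane.
\item[\emph{(ii)}] $K$ is a plane, $\Psi=\infty$ off $K$, and $N$ is a pair of planes meeting in $K$.
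\item[\emph{(iii)}] $K$ is a line, $\Psi=\frac13\dist(y,K)^3$, and $N$ is congruent to $\mathcal C$.
\item[\emph{(iv)}] $K=\{0\}$, $\Psi$ is finite, and $N$ is a nonplanar cone with smooth link.
\end{itemize}
If $\Psi$ is even in case \emph{(iv)}, then $\Psi=\frac2{15}|y|^3$ and $N$ is the Lawson--Osserman cone.
\end{thm}

\begin{note}
If $K$ is the $y_1$-axis in (iii) and $z_3=y_2+iy_3$, then $N$ is given by $|z_1|=|z_2|=|z_3|$ and $iz_1z_2z_3\geq0$. This is $\mathcal C$. If $\Psi=\frac2{15}|y|^3$, then $N$ is the graph $y=\sqrt5\,\mu(z)/|z|$, which is the Lawson--Osserman cone.
\end{note}

\subsection{The four types}

\begin{proof}[Proof of the alternatives in Theorem \ref{conethm}]
Suppose first that $\Psi$ is not everywhere finite. Its domain is a convex cone, so it lies in a half-space $\{\langle y,e\rangle\leq0\}$ with $|e|=1$. A linear function has mean zero on the link of a stationary cone. Hence $\langle y,e\rangle=0$ on $\spt N$, and in particular $\bd K\subseteq e^\perp$. Thus either $K$ is the whole half-space, which is case (i), or $K\subseteq e^\perp$. In the second case $\langle y,e\rangle=0$ on all of $G$, so $\langle X(p),e\rangle=\langle p,e\rangle$. One angle is then $\pi/2$ and the other two vanish almost everywhere. So $X(p)=\langle p,e\rangle e$, which is case (ii).

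From now on $\Psi$ is finite. We claim that $\Psi$ is smooth on $\{\Psi>0\}$. There $\langle X,y\rangle=3\Psi>0$, so $G$ is smooth, and $(y,2X)$ is tangent to $G$. If one angle were $\pi/2$, the tangent space would be $e^\perp\oplus\R e$ for some $e$, forcing $\langle X,y\rangle=0$. So $G$ is a smooth graph over $y$, as claimed, and \eq{sigmaeq} holds classically. It is elliptic, since $\sigma_1(D^2\Psi)I-D^2\Psi>0$.

If $K=\{0\}$ we are in case (iv). The cone is not a plane, because the only circle-invariant 4-plane meeting $\{z=0\}$ at the origin alone is $\{y=0\}$.

Otherwise, choose a unit vector $e\in\bd K$. Since $\Psi$ is convex and vanishes on the ray through $e$, the functions $\Psi(y+te)$ decrease as $t\to\infty$. Their limit $\Psi'\leq\Psi$ is a finite homogeneous entire solution which is constant along $e$. It is nonzero by Lemma \ref{nondeglem}. If the core of $\Psi'$ were larger than $\R e$, we could repeat this step and obtain a nonzero finite homogeneous solution depending on one variable. That contradicts \eq{sigmaeq}. So $\Psi'$ is positive on $e^\perp\setminus\{0\}$.

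Let $\kappa$ and $s$ be the curvature and support function of the closed convex curve $\{\Psi'=1/3\}\subseteq e^\perp$. On this curve $|\nabla\Psi'|=1/s$ and $\sigma_2(D^2\Psi')=2\kappa/s^3$, so $s=\kappa^{1/2}$. By \cite{Andrews}, a closed embedded convex curve with $s=\kappa^\alpha$, where $\alpha>1/3$, is the unit circle about the origin. Hence $\Psi'=\rho^3/3$, where $\rho=\dist(y,\R e)$.

It remains to show that $\Psi=\Psi'$. If not, the strong maximum principle gives $\Psi>\rho^3/3$ wherever $\rho>0$. Put $t=\langle y,e\rangle$ and $\chi=\frac14-(t-1)^2$. On $U=\{|t-1|<1,\ \rho<1/2\}$ define
$$u=\tfrac13\rho^3+\ep\rho^3(\chi+\rho^2).$$
For small $\ep>0$ we have $u\leq\Psi$ on $\partial U$ and on the axis. On functions of $(t,\rho)$, the linearisation of \eq{sigmaeq} at $\rho^3/3$ is $\rho(3\partial_t^2+\partial_\rho^2)$. Therefore
$$\sigma_2(D^2u)-2|\nabla u|=\ep\rho^2(6\chi+14\rho^2)+O\big(\ep^2\rho^2(\chi^2+\rho^2)\big).$$
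Where $\rho>0$ and $\chi+\rho^2>0$ we have $\chi^2+\rho^2\leq C(\chi+2\rho^2)$, so for small $\ep$ this expression is positive, as is $\Delta u$. A positive maximum of $u-\Psi$ would occur at such a point. There $\nabla u=\nabla\Psi$ and $D^2u\leq D^2\Psi$, contradicting \eq{sigmaeq}, since $\sigma_2$ is increasing on the cone $\{\sigma_1>0,\sigma_2>0\}$. So $\Psi\geq u$ on $U$.

For a unit vector $e'\perp e$ and small $\rho$ we deduce that
$$\Psi(e'+\rho^{-1}e)=\rho^{-3}\Psi(e+\rho e')\geq\tfrac13+\tfrac\ep4 .$$
The left-hand side tends to $\Psi'(e')=1/3$ as $\rho\to0$, a contradiction.
\end{proof}

\subsection{Uniqueness of the Lawson--Osserman cone}

Here $\Psi$ is of type (iv) and $\Sigma$ is the link of $N$. We test a sharp Poincar\'e inequality on $\Sigma$ with a map built from $\Psi$. Ivaki and Milman \cite{IvakiMilman} use this strategy for self-similar solutions of curvature flows. The continuity argument in Lemma \ref{poincarelem} follows Hilbert's proof of Minkowski's quadratic inequality.

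On $\R^3\setminus\{0\}$ put
$$X=\nabla\Psi,\quad R=|X|,\quad n=X/R,\quad H=D^2\Psi,\quad F=\sigma_1(H)I-H,$$
and define $Pf=\tr(FD^2f)$ and $\Gamma(f,f')=\langle F\nabla f,\nabla f'\rangle$. We view functions of $y$ as circle-invariant functions on $N$. In an eigenbasis of $H$ we have $\langle\nabla^Ny_i,\nabla^Ny_j\rangle=\delta_{ij}\cos^2\vt_i$. Since $\sum\vt_i=\pi/2$,
$$\cos^2\vt_i=\cos\vt_1\cos\vt_2\cos\vt_3\,(\tan\vt_j+\tan\vt_k).$$
The $y_i$ are harmonic on $N$. So there is a smooth positive function $m$ with
\begin{equation}\label{lapeq}
\langle\nabla^Nf,\nabla^Nf'\rangle=m\,\Gamma(f,f'),\qquad\Delta_Nf=m\,Pf .
\end{equation}
For smooth $f$ on $\R^3\setminus\{0\}$, homogeneous of degree 1, define
$$Q(f)=-\int_\Sigma f\Delta_Nf=\int_\Sigma\big(|\nabla^\Sigma f|^2-3f^2\big).$$

\begin{lem}\label{poincarelem}
If $\Psi$ is even and $f$ is odd, then $Q(f)\geq0$, with equality only if $f$ is linear.
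\end{lem}

\begin{proof}
Identify $\Sigma/{\rm U}(1)$ with $\mathcal S^2$ using $y/|y|$. By \eq{lapeq}, $Q$ is the quadratic form of a self-adjoint elliptic operator $f\mapsto-\tr(AD^2f)$ on $L^2(\mathcal S^2)$, where $A$ is a positive multiple of $F$. The operator with $A=I$ is $-\Delta_{\mathcal S^2}-2$, which has exactly one negative eigenvalue.

Every convex combination of these two operators is self-adjoint and elliptic. By \cite{HNY}, a solution of a uniformly elliptic equation $\tr(AD^2f)=0$ on $\R^3\setminus\{0\}$ which is homogeneous of degree 1 is linear. So each of these combinations has as its kernel exactly the linear functions, and the number of negative eigenvalues is constant along the path. Hence $Q$ has index one. It is negative on the even function which equals 1 on $\Sigma$. Even and odd functions are $Q$-orthogonal, and the lemma follows.
\end{proof}

\begin{lem}\label{identitylem}
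The map $\xi=RX/\Psi$ is homogeneous of degree 1, and its components satisfy $\sum_kQ(\xi_k)=0$.
\end{lem}

\begin{proof}
Write $\sigma_k=\sigma_k(H)$, so that $\sigma_2=2R$. The Cayley--Hamilton theorem gives
$$FH=\sigma_2I-\cof H,\qquad HFH=\sigma_2H-\sigma_3I .$$
Homogeneity gives $Hy=2X$ and $\langle X,y\rangle=3\Psi$, and hence $(\cof H)X=\frac12\sigma_3y$. We have $\nabla R=Hn$ and $P\Psi=2\sigma_2=4R$. Differentiating \eq{sigmaeq} gives $PX=2Hn$.

Put $\alpha=\log R$, $\beta=\log\Psi$ and $E=\sum_k\Gamma(n_k,n_k)$. Then
$$\Gamma(\alpha,\alpha)=\frac{2\langle Hn,n\rangle}R-\frac{\sigma_3}{R^2}\,,\qquad
PR-RE=\langle n,PX\rangle=2\langle Hn,n\rangle .$$
These give the first of the following three identities, and the other two are immediate from the formulae above:
\begin{equation}\label{threeeq}
P\alpha-E=\frac{\sigma_3}{R^2}\,,\qquad
\Gamma(\alpha,\beta)=\frac{2R}\Psi-\frac{3\sigma_3}{2R^2}\,,\qquad
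P\beta+\Gamma(\beta,\beta)=\frac{4R}\Psi\,.
\end{equation}

Let $\gamma=2\alpha-\beta$, so that $\xi=e^\gamma n$, and let $\tau=\alpha-\frac23\beta$. By \eq{lapeq},
\begin{align*}
\sum_k\xi_k\Delta_N\xi_k&=me^{2\gamma}\big(P\gamma+\Gamma(\gamma,\gamma)-E\big),\\
{\rm div}_N\big(e^{2\gamma}\nabla^N\tau\big)&=me^{2\gamma}\big(P\tau+2\Gamma(\gamma,\tau)\big).
\end{align*}
The difference of the two brackets is
$$(P\alpha-E)+\tfrac23\Gamma(\alpha,\beta)-\tfrac13\big(P\beta+\Gamma(\beta,\beta)\big),$$
which vanishes by \eq{threeeq}. The function $\tau$ is homogeneous of degree 0, so $e^{2\gamma}\nabla^N\tau$ is tangent to $\Sigma$. Its divergence therefore integrates to zero over $\Sigma$.
\end{proof}

\begin{proof}[Proof of the last statement of Theorem \ref{conethm}]
If $\Psi$ is even then $\xi$ is odd. By Lemmas \ref{poincarelem} and \ref{identitylem}, $\xi=My$ for a constant matrix $M$, which is invertible as $\xi\neq0$. It follows that
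$$2\,d\sqrt\Psi=|My|^{-1/2}\zeta,\qquad\text{where }\zeta=\langle My,dy\rangle .$$
Thus $\zeta\w d\zeta=0$. Since $d\zeta$ is constant and $\zeta$ takes every nonzero value, $d\zeta=0$ and $M$ is symmetric. Then $d|My|^2\w\zeta=0$, so $M^2y$ is parallel to $My$ for all $y$, and $M$ is a scalar. Hence $\Psi=c|y|^3$, and \eq{sigmaeq} gives $45c^2=6c$.
\end{proof}

\subsection{Regularity}

\begin{cor}\label{regcor}
Let $\Psi$ be a solution on $\Omega\ni0$, with cycle $N$ and core $K$.
\begin{itemize}
\item[\emph{(a)}] If $K$ has an interior point, then $\spt N$ is an embedded real analytic 4-fold. The circle acts freely on it away from the fixed surface $\bd K$.
\item[\emph{(b)}] If $K$ has no interior point, then the singular set of $N$ is $K$.
\end{itemize}
\end{cor}

\begin{proof}
By Proposition \ref{freeregprop} we need only consider $y_0\in\bd K$. The core of a tangent cone at $y_0$ contains $K-y_0$. In case (a) the cone is therefore of type (i), and Theorem \ref{allardthm} applies.

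Conversely, suppose a tangent cone at $y_0$ is of type (i). Then a sequence of rescalings $\Psi_r$ tends to zero uniformly on some ball. By Lemma \ref{nondeglem}, the centre of that ball is eventually an interior point of the core of $\Psi_r$. This proves (b).
\end{proof}

\section{The Dirichlet problem}\label{dirsection}

Let $\Omega$ and $g$ be as in Theorem \ref{mainthm}. We start from Trudinger's theorem on Hessian quotient equations.

\begin{thm}[\cite{Trudinger}]\label{trudthm}
For each positive $W\in C^\infty(\overline\Omega)$ there is a unique $u\in C^\infty(\overline\Omega)$ with $D^2u>0$, $q(D^2u)=W$ and $u|_{\partial\Omega}=g$.
\end{thm}

\begin{dfn}
A continuous convex function $b$ is a \emph{barrier} if, whenever $u$ is $C^2$ and $b-u$ has a local maximum at $X$, we have $X\neq0$, $D^2u>0$ and $q(D^2u)\geq V(X)$.
\end{dfn}

The sum of a barrier and a finite convex function is a barrier. If $u$ is smooth on a bounded domain, with $D^2u>0$ and $q(D^2u)\leq V$, then a barrier which lies below $u$ on the boundary lies below $u$ throughout. The function $b_0=\frac{\sqrt{10}}3|X|^{3/2}$, which is the Legendre transform of $\frac2{15}|y|^3$, is a barrier.

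\begin{proof}[Proof of Theorem \ref{mainthm}]
\emph{The largest solution.} Choose smooth positive radial functions $V_j\leq V_{j+1}\leq V$ with $V_j=V$ for $|X|\geq1/j$. Let $u_j$ be given by Theorem \ref{trudthm} with $W=V_j$. The sequence $u_j$ is decreasing.

Given $X_0\in\partial\Omega$ and $\ep>0$, strict convexity of $\Omega$ provides an affine function $\ell$ such that
\begin{equation}\label{bdyeq}
b_0+\ell\leq g\ \text{ on }\partial\Omega,\qquad(b_0+\ell)(X_0)\geq g(X_0)-\ep .
\end{equation}
Then $u_j\geq b_0+\ell$. So the $u_j$ converge uniformly to a convex function in $C^0(\overline\Omega)$ with boundary values $g$. It is a solution by Proposition \ref{limitprop}. Let $h_0$ be its value at $0$ and call it $\Phi_{h_0}$.

Any solution $\Phi\in C^0(\overline\Omega)$ with boundary values $g$ satisfies $\Phi\leq u_j$. Otherwise $\Phi-u_j+\ep|X|^2+\langle a,X\rangle$ has an interior maximum for some $\ep>0$ and all small $a\in\R^3$. If the maximum is at $0$, then $\partial\Phi(0)=\{\nabla u_j(0)-a\}$, which can happen for at most one $a$. A maximum at any other point contradicts Lemma \ref{touchlem}(a). Hence there is no solution with $h>h_0$.

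\smallskip

\emph{Existence for $h<h_0$.} Let $\beta_j\geq0$ be smooth, radial, supported in $B_{1/j}$ and positive at $0$. Let $u_{j,a}$ be given by Theorem \ref{trudthm} with $W=V_j+a\beta_j$, for $a\geq0$. By the comparison principle, $u_{j,a}(0)$ is continuous in $a$. Comparison with quadratic functions on a small ball shows that it tends to $-\infty$ as $a\to\infty$. Since $u_{j,0}(0)\geq h_0$, we may choose $a_j$ with $u_{j,a_j}(0)=h$.

The functions $u_{j,a_j}$ are convex, bounded above by $\max g$ and equal to $h$ at $0$. So they are uniformly bounded and locally uniformly Lipschitz. They lie below the harmonic extension of $g$. In \eq{bdyeq} we may take $\ell$ so steep that $b_0+\ell$ lies below all of them on a fixed ball about $0$, and then $b_0+\ell$ lies below them on $\Omega$ for large $j$. A subsequence therefore converges uniformly to a solution $\Phi_h$ with the required values.

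For every $h\leq h_0$ we now have smooth \emph{approximants}, namely $u_j$ or $u_{j,a_j}$. They converge uniformly to $\Phi_h$ and solve \eq{maineq} on $\Omega_j=\Omega\setminus\overline B_{1/j}$. Any solution with the same data differs from them by $o(1)$ on $\partial\Omega_j$. So it equals $\Phi_h$ by Corollary \ref{compcor}. This proves (a).

\smallskip

\emph{The cores.} Let $K_h$ be the core of $\Phi_h$, which is nonempty and compact. Let $d=\max_{\overline\Omega}|X|$ and $\delta=(h_0-h)/d$. Applying Corollary \ref{compcor} on $\Omega_j$ to $u_j+\delta(|X|-d)-o(1)$ gives
$$\Phi_h\geq\Phi_{h_0}+\delta(|X|-d),$$
with equality at $0$. Hence $K_h\supseteq K_{h_0}+B_\delta$, and $K_h$ has an interior point if $h<h_0$.

Suppose $K_{h_0}$ contained a ball $B_\delta(y_0)$. Then $u_j\geq\Phi_{h_0}\geq h_0+\langle y_0,X\rangle+\delta|X|$. For small $r$, the barrier $h_0+\langle y_0,X\rangle+b_0+\delta r/2$ would lie below every $u_j$ on $\partial B_r$, and hence at $0$. This contradicts $u_j(0)\to h_0$. So $K_{h_0}$ has no interior point. Corollary \ref{regcor} now gives (c) and the regularity in (b).

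\smallskip

\emph{Topology.} If $\partial\Phi_h(X)$ contained a segment for some $X\in\Omega\setminus\{0\}$, then by analyticity $N(\Phi_h)$ would contain a whole line $\Lambda\times\{z\}$. This is impossible, as $\partial\Phi_h(X)$ is compact. So $\Phi_h$ is $C^1$ on $\Omega\setminus\{0\}$, and $N(\Phi_h)\setminus\{z=0\}$ is a graph over $\mu^{-1}(\Omega)\setminus\{0\}$.

For $h<h_0$, the quotient of the 4-fold by the circle is a 3-manifold with boundary $\bd K_h\cong\mathcal S^2$ and interior $\Omega\setminus\{0\}$. It is therefore $\mathcal S^2\times[0,1)$. The circle bundle over the interior is the Hopf bundle, so the 4-fold is the associated open disc bundle. This completes (b).

\smallskip

\emph{Symmetric data.} In (d), uniqueness shows that $\Phi_{h_0}$ is invariant under the group. The linear span of $K_{h_0}$ is then an invariant proper subspace, so $K_{h_0}=\{0\}$ and the cycle is a graph. Every tangent cone at $0$ is invariant, so it is of type (iv) and even. By Theorem \ref{conethm} it is the Lawson--Osserman cone.
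\end{proof}

Comparing a barrier with $u_j$ on $\Omega$, and with the approximants on $\Omega_j$, gives the following.

\begin{lem}\label{barrierlem}
If $b$ is a barrier with $b\leq g$ on $\partial\Omega$, then $b(0)\leq h_0$, and $b\leq\Phi_h$ whenever $b(0)\leq h\leq h_0$.
\end{lem}

\section{Examples}\label{exsection}

The radial solutions of \eq{sigmaeq} with core $\overline B_a$ satisfy
$$|\nabla\Psi|=\tfrac25\big(|y|^2-a^{5/2}|y|^{-1/2}\big)\qquad\text{for }|y|\geq a .$$
Their cycles lie in $\{|y|(4|y|^2-5|z|^2)^2=16a^5\}$ and are the Harvey--Lawson 4-folds called $M_c^+$ in \cite{Lotay}. We obtain new entire solutions by rescaling solutions of the Dirichlet problem.

Throughout this section $\Omega$ is the unit ball, $X=(X_1,X')$, $y=(y_1,y')$ and
$$g_s=\tfrac23+sX_1^2\qquad(s\geq0).$$
The solutions and their approximants are even in each coordinate and invariant under rotations about the first axis, by uniqueness.

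\subsection{A nonplanar coassociative {\boldmath $\R^4$}}

Let $\Phi_*=\frac23|X'|^{3/2}$. On the plane $\{X_1=0\}$ it satisfies $\det D^2\Phi_*=V$.

\begin{lem}
For $0<\eta\leq1$, the function $b_\eta=(1+\eta)\Phi_*+2\eta^{-1}|X_1|^{3/2}$ is a barrier.
\end{lem}

\begin{proof}
No $C^2$ function touches $b_\eta$ from above where $X_1=0$ or $X'=0$. Elsewhere, the Hessian has the eigenvalue $\Lambda=\frac3{2\eta}|X_1|^{-1/2}$ and a $2\times2$ block with determinant $D=(1+\eta)^2/(2|X'|)$ and trace $T=\frac32(1+\eta)|X'|^{-1/2}$. The inequality $q\geq V$ reads $\Lambda(D/V-1)\geq T$. Since $D/V-1\geq2\eta|X|/|X'|$, it follows from $2|X|\geq(1+\eta)|X_1|^{1/2}|X'|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entirethm}(a)]
\emph{Long thin cores.} Fix $\eta<1/9$. The barrier
$$b=b_\eta+\eta|X|+|X_1|-3\eta$$
lies below $g_s$ on $\partial\Omega$ if $s$ is large. By Lemma \ref{barrierlem} there is a solution $\Phi$ with boundary values $g_s$ such that $\Phi\geq b$ and $\Phi(0)=-3\eta=b(0)$. Its core $K_\eta$ contains $B_\eta+[-1,1]e_1$, so its cycle $N_\eta$ is nonsingular.

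By Hadamard's inequality, $q(H)$ is less than each principal $2\times2$ minor of a positive definite matrix $H$. So on the annulus $\{X_1=0,\ 1/j<|X'|<1\}$ the approximants satisfy the two-dimensional inequality $\det D^2u>V$. They equal $\Phi_*$ on the outer circle, and for large $j$ they are negative on the inner one. Hence $\Phi\leq\Phi_*$ on $\Omega\cap\{X_1=0\}$. Every $y\in K_\eta$ therefore satisfies $\langle y',X'\rangle\leq\Phi_*(X')+3\eta$ for $|X'|\leq1$, which gives
\begin{equation}\label{thineq}
K_\eta\subseteq\{|y'|^3\leq9\eta\}.
\end{equation}

\smallskip

\emph{Rescaling at the tip.} Let $y_\eta$ be the point of $\bd K_\eta$ on the positive $y_1$-axis. Suppose $r\leq1$ and $\Theta_{N_\eta}(y_\eta,r)\leq1+\ep_0$. The fixed surface $\bd K_\eta$ is totally geodesic in $N_\eta$. By Theorem \ref{allardthm} it has second fundamental form at most $(c_0r)^{-1}$ in $B_{c_0r}(y_\eta)$. It thus contains an almost flat disc of radius comparable to $r$, and \eq{thineq} forces $r\leq C\eta^{1/3}$.

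The density of $N_\eta$ at $y_\eta$ is 1. So there are radii $r_\eta\to0$ with $\Theta_{N_\eta}(y_\eta,r_\eta)=1+\ep_0$. By Proposition \ref{limitprop}, a subsequence of $r_\eta^{-1}(N_\eta-y_\eta)$ converges to the cycle $N$ of an entire solution. This solution is invariant under rotations about the $y_1$-axis, and its core $K$ contains the negative $y_1$-axis. Moreover $0\in\spt N$ and $\Theta_N(0,1)=1+\ep_0$.

By Theorem \ref{allardthm} the origin is a regular point of $N$. By Corollary \ref{regcor}(b), $K$ has an interior point. By Corollary \ref{regcor}(a), $\spt N$ is a properly embedded real analytic 4-fold.

\smallskip

\emph{The cone at infinity.} Any tangent cone at infinity has density at least $1+\ep_0$, so it is not of type (i). Its core is rotationally symmetric and contains the negative $y_1$-axis, so it is not of type (ii) or (iv). Hence it is the cone $\mathcal C$ with core the $y_1$-axis.

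\smallskip

\emph{Topology.} Any line in $K$ is parallel to a line in the core of the cone at infinity. If $K$ contained a line it would therefore contain the whole $y_1$-axis. Since $K$ is rotationally symmetric and has interior, $0$ would then be an interior point, which is false. So $K$ is an unbounded closed convex set with interior which contains no line.

The coordinate $p$ identifies $\spt N/{\rm U}(1)$ with the complement of the interior of $K$. This 3-manifold is homeomorphic, and hence diffeomorphic, to $\R^2\times[0,\infty)$. The circle action is free over the interior and fixes the points over the boundary. Hence $\spt N$ is diffeomorphic to $\R^2\times\C$.
\end{proof}

\subsection{A complete cycle with one singular point}

\begin{proof}[Proof of Theorem \ref{entirethm}(b)]
Let $\Phi^s$ be the largest solution with boundary values $g_s$, and let $N^s$ be its cycle. Comparison of the approximants shows that $\Phi^s$ depends continuously on $s$ in $C^0(\overline\Omega)$. Its core is symmetric and has no interior, so $0\in\spt N^s$.

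Every tangent cone of $N^s$ at $0$ is even. By Theorem \ref{conethm}, the density of $N^s$ at $0$ is $16/9$, $\pi/\sqrt3$ or $2$. Call $s$ \emph{good} in the first case. The value $s=0$ is good, as $\Phi^0-b_0$ is constant. The set of values which are not good is closed, by upper semicontinuity of density.

We claim there are good values $s_j$ such that
\begin{equation}\label{goodeq}
\liminf_{j\to\infty}\Theta_{N^{s_j}}(0,r)\geq\pi/\sqrt3\qquad\text{for all }r\in(0,1).
\end{equation}
If some value is not good, let $s_j$ increase to the least such value. If all values are good, let $s_j\to\infty$. In that case $\Phi^s\geq b_0+sX_1^2-1$ by Lemma \ref{barrierlem}, and $\Phi^s(0)\leq2/3$ by convexity. A subsequence of $\Phi^{s_j}-\Phi^{s_j}(0)$ thus converges to an even solution on $\Omega$ which is infinite off $\{X_1=0\}$. Its cycle contains $0$ in its support and is invariant under translation along the $y_1$-axis. Its tangent cones at $0$ are therefore of type (ii) or (iii), and \eq{goodeq} follows.

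Since $16/9<9/5<\pi/\sqrt3$, there are radii $r_j\to0$ with $\Theta_{N^{s_j}}(0,r_j)=9/5$. A subsequence of $r_j^{-1}N^{s_j}$ converges to the cycle $N$ of an even, rotationally symmetric, entire solution $\Phi$, with $0\in\spt N$ and $\Theta_N(0,1)=9/5$.

A tangent cone of $N$ at $0$ is even and has density at most $9/5$, so it is the Lawson--Osserman cone. The core of $\Phi$ is contained in the core of this cone, so it is $\{0\}$. Hence $0$ is the only singular point of $N$.

A tangent cone at infinity is even and has density at least $9/5$, so it is of type (ii) or (iii). To exclude (ii), let $S$ exchange $X_1$ and $X_2$, and let $U=\{|X_1|>|X_2|\}$. An approximant $u$ of $\Phi^s$ satisfies $u\circ S=u$ where $|X_1|=|X_2|$, and $u\circ S\leq u$ on $U\cap\partial\Omega$. Both $u$ and $u\circ S$ solve the same equation, so $u\circ S\leq u$ on $U\cap\Omega$. This inequality is preserved by rescaling and, as $U$ is open, by epi-convergence. It thus holds on $U$ for the potential of the cone at infinity. A rotationally symmetric cone of type (ii) has a potential which vanishes on the $X_1$-axis and is infinite elsewhere, and this violates the inequality. So the cone at infinity is $\mathcal C$, with core the $y_1$-axis.
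\end{proof}

\end{document}
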